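\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Estimation of Discrete Distributions from Untrusted Batches in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of a distribution on $d$ symbols from $m$ servers that hold $n$ observations each, when an $\eps$-fraction of the servers is adversarial and the others sample from distributions within $\ell_1$-distance $\eta$ of the target. Qiao and Valiant showed that the optimal error is of order $\eta+\eps/\sqrt n$ and asked whether it can be attained efficiently. The polynomial-time estimators found since then lose a factor $\sqrt{\log(1/\eps)}$. We remove this factor. For every $n$ and all $m\gtrsim d$, we attain the minimax rate $\eta+\eps/\sqrt n+\sqrt{d/(mn)}$ in polynomial time. We also show that if the adversary may replace honest batches, then statistical query algorithms cannot avoid the factor. The lower bound comes from comparing the experiment at a single server with a Gaussian location model. As a by-product of the estimator, we learn a Gaussian with unknown mean and covariance under additive contamination to the optimal total variation error $O(\eps)$, in time polynomial in the dimension and in $1/\eps$.
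\end{abstract}

\section{Introduction}

In federated learning, a central server draws conclusions from data that it has not collected itself. The data arrive in batches from phones, sensors or hospitals. Some of these sources may be faulty, and some may be trying to steer the outcome. Robust statistics has studied contaminated samples since the work of Huber~\cite{huber}. The federated setting adds a useful piece of structure: the adversary controls entire batches, and every honest batch is informative by itself.

Qiao and Valiant~\cite{qv} quantified this for discrete distributions. If an $\eps$-fraction of batches of size $n$ is adversarial, the best possible $\ell_1$-error is of order $\eps/\sqrt n$, whereas the empirical distribution can be off by $\eps$. Their two estimators take time exponential in the alphabet size $d$ and in $n$, respectively, and they asked for an efficient one. Later work~\cite{clm1,jo,clm2} reached polynomial time, with error of order $\eps\sqrt{\log(1/\eps)}/\sqrt n$. To our knowledge, it has remained open whether the extra factor is necessary for efficient estimators.

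In this paper we settle the question. In the model of~\cite{qv}, the minimax rate is attained in polynomial time with the optimal number of batches, for every batch size. If the adversary may also remove honest batches, the factor $\sqrt{\log(1/\eps)}$ is necessary for statistical query algorithms.

For the lower bound, we use an idea of Vuursteen~\cite{vuursteen}, who studied testing under bandwidth and privacy constraints. If the multinomial experiment at one server is close to a Gaussian experiment in Le Cam's sense, then each server can convert its own data. The conversion respects the constraints, so results for the Gaussian model carry over. We apply this idea to a different restriction, namely that servers cannot be trusted. Our hardness result is a direct application, with a conversion that works once $n$ is slightly larger than $d$. For the estimator, we cannot use a conversion, because the two experiments need not be close when $n$ is small. We instead design a procedure that reads its data only through a few smooth statistics, and we control those statistics directly.

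Section~\ref{sec:problem} formulates the problem and Section~\ref{sec:results} states the main results. Section~\ref{sec:method} explains the comparison and defines the estimator. Section~\ref{sec:gauss} applies the same procedure to Gaussians with unknown covariance. The article closes with a discussion, and all proofs are in the appendix.

\subsection{Related work}

For untrusted batches, Chen, Li and Moitra~\cite{clm1} obtained the error $\eta+\eps\sqrt{\log(1/\eps)/n}$ in quasi-polynomial time. Jain and Orlitsky~\cite{jo} gave a polynomial-time estimator with the same dependence on $\eps$ and $n$, using a number of batches linear in $d$. See also~\cite{clm2}. The estimators of~\cite{jo,clm2} discard batches along directions found by semidefinite programming. We use a relaxation of the same kind.

Efficient robust estimation in high dimension began with~\cite{dkk16,lrv}, and filtering by quadratic scores is due to~\cite{dkk16}. For a Gaussian mean under additive contamination, the error $O(\eps)$ is attainable in polynomial time~\cite{dkk18,dkpp}. Those algorithms isolate a subspace of low dimension and treat it by exhaustive search. For unknown covariance, the algorithm of~\cite{dkk18} is quasi-polynomial in $1/\eps$. Under replacement contamination, Diakonikolas, Kane and Stewart~\cite{dks} proved the statistical query lower bound that we transfer. Analogues for product distributions and Ising models are in~\cite{dksun}.

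Several ingredients of our proofs have earlier sources. Correcting a weighted estimator by its expectation under the model is classical~\cite{hampel}, as is computing that correction by simulation~\cite{gr}. Gaussian-shaped weights were used for mean-shift contamination in~\cite{dikp}. Splitting a Gaussian observation into independent weaker copies is a standard step in average-case reductions~\cite{bbh}. What is new here is a filter that optimizes the shape of the weight against a simulated reference sample, together with its analysis and its application to batches.

\subsection{Notation and notions}

We write $\mathbb S^d$ for the probability simplex in $\R^d$, $e_i$ for the $i$th standard basis vector, and $\Phi$ for the standard normal distribution function. For a signed measure $\mu$ we write $\mu f=\int f\,d\mu$. For a Markov kernel $K$, the law $PK$ is obtained by drawing from $P$ and then applying $K$. The letter $C$ denotes a universal constant that may change between occurrences, and $a\lesssim b$ means $a\le Cb$. For a positive semidefinite matrix $Y$ we set
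\[
w_Y(x)=\exp(-x^\top Yx).
\]
Running times count arithmetic operations on reals, evaluations of $\exp$ and $\Phi^{-1}$, and draws of uniform or Gaussian variables. Semidefinite programs are solved only to inverse polynomial accuracy.

\section{Problem formulation}\label{sec:problem}

\subsection{The distributed framework with untrusted servers}

Each of $m$ servers reports a batch of $n$ symbols from $\{1,\dots,d\}$. We write $\mathsf M_r$ for the law of $n$ independent draws from $r\in\mathbb S^d$, and $N\in\R^d$ for the vector of counts of a batch. The first model is that of~\cite{qv}.

\begin{definition}\label{def:add}
In the \emph{additive model} with target $q\in\mathbb S^d$, a fixed set $H$ of at least $(1-\eps)m$ servers is honest. The honest batches are independent with laws $\mathsf M_{q_j}$, $j\in H$, for fixed $q_j$ satisfying $\|q_j-q\|_1\le\eta$. An adversary inspects these batches and chooses the other batches arbitrarily. The estimator does not know $H$.
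\end{definition}

The second model also allows honest data to be suppressed. We use it only for lower bounds, so we give it in a weak form, with no heterogeneity and a non-adaptive adversary.

\begin{definition}\label{def:rep}
In the \emph{replacement model} at level $\eps$ for a family $\{P_\theta\}$, the observations are i.i.d.\ from an unknown law $\tilde P$ with $\|\tilde P-P_\theta\|_{\TV}\le\eps$.
\end{definition}

\subsection{Efficient estimation}

The goal is an estimator $\hat q$ for which $\|\hat q-q\|_1$ is small with high probability. In the additive model, and in the range $m\gtrsim d$, $\eta\le1$, no estimator improves on the rate
\begin{equation}\label{eq:rate}
\eta+\frac{\eps}{\sqrt n}+\sqrt{\frac d{mn}}.
\end{equation}
The first two terms are the lower bound of~\cite{qv}. The third is the classical rate for $mn$ clean observations.

Computational lower bounds are stated for \emph{statistical query algorithms}~\cite{kearns}. Such an algorithm adaptively submits functions $\varphi$ with values in $[-1,1]$ and receives $\tilde P\varphi$ up to an additive error, called the tolerance.

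\section{Minimax rates in polynomial time}\label{sec:results}

Our main theorem shows that~\eqref{eq:rate} can be attained efficiently. It is proved in Appendix~\ref{app:proofs}.

\begin{theorem}\label{thm:main}
There are universal constants $\eps_0,C>0$ and a randomized estimator $\hat q$, computable from the batches and $\eta$ in time polynomial in $m,n,d$, with the following property. In the additive model, if $\eps\le\eps_0$, $\gamma\in(0,1)$ and $m\ge C(d+\log(1/\gamma))$, then with probability at least $1-\gamma$,
\[
\|\hat q-q\|_1\le C\left(\eta+\frac{\eps}{\sqrt n}+\sqrt{\frac{d+\log(1/\gamma)}{mn}}\right).
\]
\end{theorem}

In particular, $m\asymp d/\eps^2$ batches suffice for the error $O(\eta+\eps/\sqrt n)$. The estimator does not need to know $\eps$. There is no condition relating $n$ to $d$, and no lower bound on the entries of $q$.

The replacement model behaves differently. The next theorem shows that it is at least as hard as robust estimation of a Gaussian mean.

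\begin{theorem}\label{thm:red}
Let $\eps\in(0,1/4)$, $d\ge4k$ and $n\ge6k\log(2k/\eps)$. Suppose that an algorithm estimates $q$ to $\ell_1$-error $a/\sqrt n$ in the replacement model at level $2\eps$ for $\{\mathsf M_q:q\in\mathbb S^d\}$. Then there is an algorithm that estimates $\mu$ to Euclidean error $Ca$ in the replacement model at level $\eps$ for $\{N(\mu,I_k):\|\mu\|_2\le1\}$.

The second algorithm uses the same number of observations and polynomial additional time, and its failure probability is larger by at most $e^{-k/C}$. If the first algorithm is a statistical query algorithm, then the second can be taken to be one with the same number of queries, tolerance and failure probability.
\end{theorem}

We combine this with the following result of~\cite[Theorem 1.2]{dks}, whose hard instances satisfy $\|\mu\|_2\le1$. For every $M$ there are $c_M,\eps_M>0$ such that, for $\eps<\eps_M$ and all sufficiently large $k$, a statistical query algorithm that estimates $\mu$ to error $c_M\eps\sqrt{\log(1/\eps)}$ in this Gaussian problem makes more than $k^M$ queries or uses a tolerance below $k^{-M}$.

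\begin{corollary}\label{cor:sq}
For every $A\ge1$ there are $c_A,\eps_A>0$ such that the following holds for $\eps<\eps_A$, all sufficiently large $d$, and $n=\lceil2d\log(d/\eps)\rceil$. No statistical query algorithm with at most $(dn)^A$ queries of tolerance at least $(dn)^{-A}$ estimates $q$ to $\ell_1$-error $c_A\eps\sqrt{\log(1/\eps)/n}$ in the replacement model at level $\eps$.
\end{corollary}

Thus the factor in earlier work reflects a real obstacle. To remove it, an estimator has to use the fact that all honest batches are present in the data.

\section{Deriving the rates}\label{sec:method}

The transfer principle of~\cite{vuursteen} takes the following form when servers are untrusted.

\begin{lemma}\label{lem:transfer}
Let $K$ be a Markov kernel with $\|P_\theta K-Q_\theta\|_{\TV}\le\varrho$ for all $\theta$. Applying $K$ to each observation turns the replacement model at level $\eps$ for $\{P_\theta\}$ into an instance of the replacement model at level $\eps+\varrho$ for $\{Q_\theta\}$. Each statistical query to the new model is a statistical query to the old one, with the same tolerance.
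\end{lemma}

In~\cite{vuursteen} the errors of the $m$ conversions add up. Here they are absorbed into the contamination level, so $\varrho\le\eps$ is enough. Theorem~\ref{thm:red} follows by constructing a suitable $K$.

One would like to prove Theorem~\ref{thm:main} by converting in the other direction and calling the Gaussian algorithm of~\cite{dkk18}. A conversion error acts like a replacement, however, and so it destroys the additive structure unless it is very small. Carter's bound~\cite{carter} on this error is of order $d\log d/\sqrt n$, and the error stays bounded away from zero in a range where $d\gg n$~\cite[Theorem 3]{vuursteen}. We therefore need a procedure that asks less of the model.

\paragraph{A procedure for the Gaussian model.}
Let $D$ be the empirical law of contaminated observations from $N(\mu,I)$, centred at a current guess for $\mu$. Let $Q$ be the empirical law of clean observations simulated from that guess, centred in the same way. We move the guess by $(D-Q)(wx)$, for a weight function $w$.

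Standard filters can afford to discard only about an $\eps$-fraction of the honest data. Our weight may discard a small \emph{constant} fraction, because it does almost the same to the simulated data and the two biases largely cancel. With this larger budget, it can reduce the influence of the adversary to $O(\eps)$.

We use weights $w_Y$. Up to normalization, $w_Y(x)$ is the density at the origin of $x$ plus Gaussian noise with precision matrix $2Y$. Choosing $Y$ thus amounts to choosing a local Gaussian randomization. Fix a bounded set $V$ of test vectors and a compact convex set $\cY$ of positive semidefinite matrices that contains $0$ and every $vv^\top$, $v\in V$. Fix also $c\in(0,1]$, an accuracy $\zeta>0$ and a number of steps $T$.

\begin{definition}[The filter]\label{def:filter}
Set $Y_0=0$. For $t=0,\dots,T-1$, choose $S_t\in\cY$ that maximizes
\[
S\mapsto(D-Q)\big(w_{Y_t}(x)\,x^\top Sx\big)
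\]
up to an additive error $\zeta$. Let $g_t$ be the value attained, and set $Y_{t+1}=Y_t+(c/T)S_t$. Return $w=w_{Y_t}$ for a step $t$ at which $g_t$ is smallest.
\end{definition}

The next lemma is deterministic and makes no reference to a particular model.

\begin{lemma}\label{lem:filter}
Let $D=(1-\eps)G+\eps B$, where $G,B,Q$ are finitely supported probability measures. Suppose that $x^\top Sx\le b$ on the supports of $D$ and $Q$ for all $S\in\cY$, and that $T\ge b^2/\zeta$. Suppose also that, for some $\delta\ge0$ and $\sigma\ge1$, and for all $Y\in c\cY$ and $v\in V$,
\[
|(G-Q)w_Y|\le\delta,\qquad|(G-Q)(w_Y\ip vx^2)|\le\delta,\qquad Q\ip vx^2\le\sigma^2.
\]
Then the weight $w$ returned by the filter satisfies, for all $v\in V$,
\[
\big|(D-Q)(w\ip vx)-(1-\eps)(G-Q)(w\ip vx)\big|\le3\sqrt{\eps(\delta+\zeta+\eps\sigma^2)/c}.
\]
\end{lemma}

In our applications $\delta$ is of the order of the current error. The adversary therefore contributes about $\eps+\sqrt{\eps\delta}$ to the next error, and iteration drives the error down to order $\eps$.

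\paragraph{The multinomial model.}
In a Gaussian location model, shifting the mean by $h$ changes the expectation of a smooth function $f$ by an average of $\ip h{\nabla f}$. This is what controls the comparison of $G$ with $Q$. A multinomial batch obeys an identity of the same form for every $n$, and it yields the following bounds. From now on, for batches, we take
\[
V=\{-1,1\}^d,\qquad\cY=\{S\succeq0:S_{ii}\le1\text{ for all }i\}.
\]

\begin{lemma}\label{lem:compare}
Let $p\in\mathbb S^d$ and $s\ge n^{-1/2}$. Let $P_r$ be the law of $x=(N/n-p)/s$ under $\mathsf M_r$. If $\|r-p\|_1\le\Lambda s$ with $\Lambda\le2$, then for all $c\in(0,1]$, $Y\in c\cY$ and $v\in V$,
\begin{align*}
|(P_r-P_p)w_Y|&\le\Lambda,\\
|(P_r-P_p)(w_Y\ip vx^2)|&\le26\Lambda,\\
|(P_r-P_p)((1-w_Y)\ip vx)|&\le22\sqrt c\,\Lambda.
\end{align*}
\end{lemma}

The first two bounds supply the hypotheses of Lemma~\ref{lem:filter}. The third is the cancellation of biases described above.

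\paragraph{The estimator.}
Let $C_*\ge1$ be the universal constant fixed in Appendix~\ref{app:proofs}. Set
\[
c=200^{-2},\quad\zeta=1/m,\quad T=16n^2m,\quad J=\lceil\log_2(2\sqrt n)\rceil+\lceil\log_2m\rceil,
\]
and
\[
s_*=\max\{C_*\eta,n^{-1/2}\},\qquad s_t=\max\{2^{1-t},s_*\}.
\]
Start with any $p_0\in\mathbb S^d$. For $t=0,\dots,J-1$, do the following.
\begin{enumerate}
\item Let $D$ be the empirical law of $x=(N/n-p_t)/s_t$ over the $m$ reported batches.
\item Draw $mJ$ fresh batches from $\mathsf M_{p_t}$. Let $Q$ be the empirical law of the same statistic over these batches.
\item Run the filter on $D$ and $Q$ to obtain $w$.
\item Let $p_{t+1}$ be a point of $\mathbb S^d$ nearest in $\ell_1$ to $p_t+s_t(D-Q)(wx)$.
\end{enumerate}
The output is $\hat q=p_J$. The computation consists of $JT$ semidefinite programs and $J$ linear programs, all of polynomial size.

\section{Gaussian distributions with unknown covariance}\label{sec:gauss}

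Lemma~\ref{lem:filter} can be applied to the sufficient statistic of other models. For a general Gaussian distribution, it removes the quasi-polynomial dependence on $1/\eps$ in~\cite{dkk18}.

\begin{theorem}\label{thm:gauss}
There are universal constants $\eps_0,C>0$ such that the following holds for $\eps\le\eps_0$ and $m\ge(d/\eps)^C$. Suppose that at least $(1-\eps)m$ points are drawn independently from a nondegenerate $N(\mu,\Sigma)$ on $\R^d$, and that an adversary who sees them adds points to bring the total to $m$. There is an algorithm that, given the points and $\eps$, runs in time polynomial in $m$ and with probability at least $0.9$ returns $\hat\mu,\hat\Sigma$ with
\[
\|N(\hat\mu,\hat\Sigma)-N(\mu,\Sigma)\|_{\TV}\le C\eps.
\]
\end{theorem}

\section{Discussion}

We have shown that estimation from untrusted batches has no gap between statistical and computational rates in the additive model. In the replacement model, there is a gap for statistical query algorithms. The proof of Lemma~\ref{lem:filter} shows where the models differ. It applies the Cauchy--Schwarz inequality to the adversary's measure $B$, which requires $B$ to be nonnegative. Under replacement, the contamination is a signed measure, and its second moments can cancel.

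The results have some limitations. Theorem~\ref{thm:main} requires an upper bound on $\eta$, and we have not optimized $\eps_0$ or the degree of the running time. Corollary~\ref{cor:sq} concerns statistical query algorithms and batches whose size is polynomial in $d$. The sample size in Theorem~\ref{thm:gauss} is polynomial but is not shown to be optimal.

\begin{thebibliography}{99}\small
\bibitem{bbh} M. Brennan, G. Bresler and W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}, 2018.
\bibitem{carter} A. V. Carter. Deficiency distance between multinomial and multivariate normal experiments. \emph{Ann. Statist.} 30, 2002.
\bibitem{clm1} S. Chen, J. Li and A. Moitra. Efficiently learning structured distributions from untrusted batches. \emph{STOC}, 2020.
\bibitem{clm2} S. Chen, J. Li and A. Moitra. Learning structured distributions from untrusted batches: faster and simpler. \emph{NeurIPS}, 2020.
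\bibitem{dmr} L. Devroye, A. Mehrabian and T. Reddad. The total variation distance between high-dimensional Gaussians with the same mean. arXiv:1810.08693.
\bibitem{dikp} I. Diakonikolas, G. Iakovidis, D. M. Kane and T. Pittas. Efficient multivariate robust mean estimation under mean-shift contamination. \emph{ICML}, 2025.
\bibitem{dkk16} I. Diakonikolas, G. Kamath, D. M. Kane, J. Li, A. Moitra and A. Stewart. Robust estimators in high dimensions without the computational intractability. \emph{FOCS}, 2016.
\bibitem{dkk18} I. Diakonikolas, G. Kamath, D. M. Kane, J. Li, A. Moitra and A. Stewart. Robustly learning a Gaussian: getting optimal error, efficiently. \emph{SODA}, 2018.
\bibitem{dkpp} I. Diakonikolas, D. M. Kane, A. Pensia and T. Pittas. Near-optimal algorithms for Gaussians with Huber contamination: mean estimation and linear regression. \emph{NeurIPS}, 2023.
\bibitem{dks} I. Diakonikolas, D. M. Kane and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}, 2017.
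\bibitem{dksun} I. Diakonikolas, D. M. Kane and Y. Sun. Optimal SQ lower bounds for robustly learning discrete product distributions and Ising models. \emph{COLT}, 2022.
\bibitem{gr} M. G. Genton and E. Ronchetti. Robust indirect inference. \emph{J. Amer. Statist. Assoc.} 98, 2003.
\bibitem{hampel} F. R. Hampel, E. M. Ronchetti, P. J. Rousseeuw and W. A. Stahel. \emph{Robust Statistics: The Approach Based on Influence Functions}. Wiley, 1986.
\bibitem{huber} P. J. Huber. Robust estimation of a location parameter. \emph{Ann. Math. Statist.} 35, 1964.
\bibitem{jo} A. Jain and A. Orlitsky. Optimal robust learning of discrete distributions from batches. \emph{ICML}, 2020.
\bibitem{kashin} B. S. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41, 1977.
\bibitem{kearns} M. Kearns. Efficient noise-tolerant learning from statistical queries. \emph{J. ACM} 45, 1998.
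\bibitem{lrv} K. A. Lai, A. B. Rao and S. Vempala. Agnostic estimation of mean and covariance. \emph{FOCS}, 2016.
\bibitem{lt} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{qv} M. Qiao and G. Valiant. Learning discrete distributions from untrusted batches. \emph{ITCS}, 2018.
\bibitem{vuursteen} L. Vuursteen. Optimal private and communication constraint distributed goodness-of-fit testing for discrete distributions in the large sample regime. \emph{NeurIPS}, 2024.
\end{thebibliography}

\appendix

\section{Comparison of experiments with untrusted servers}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Markov kernels contract total variation, so
\[
\|\tilde PK-Q_\theta\|_{\TV}\le\|\tilde P-P_\theta\|_{\TV}+\|P_\theta K-Q_\theta\|_{\TV}\le\eps+\varrho.
\]
If $|\varphi|\le1$, then $(K\varphi)(x)=\int\varphi(y)K(dy|x)$ is bounded by $1$, and $(\tilde PK)\varphi=\tilde P(K\varphi)$.
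\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Let $r_t=p+t(r-p)$ for $t\in[0,1]$. Let $x'=(N'/n-p)/s$, where $N'$ counts $n-1$ independent draws from $r_t$. For smooth $f$, differentiating the product measure gives
\[
\frac{d}{dt}P_{r_t}f=n\sum_i(r_i-p_i)\,\E f\Big(x'+\frac{e_i}{ns}\Big).
\]
Since $\sum_i(r_i-p_i)=0$, we may subtract $\E f(x')$ from each expectation. This gives
\[
\frac{d}{dt}P_{r_t}f=\sum_i\frac{r_i-p_i}{s}\int_0^1\E\,\partial_if\Big(x'+\frac{ue_i}{ns}\Big)\,du,
\]
which is the counterpart of the identity for location models. Hence
\begin{equation}\label{eq:shift}
|(P_r-P_p)f|\le\Lambda\sup_{t,u,i}\E|\partial_if(y)|,\qquad y=x'+\frac{ue_i}{ns}.
\end{equation}

We next bound the second moments of $y$. Its mean is $s^{-1}\{r_t-p+(ue_i-r_t)/n\}$, which has $\ell_1$-norm at most $2+2/(ns)\le4$. Its covariance is at most $\mathrm{diag}(r_t)/(ns^2)\preceq\mathrm{diag}(r_t)$. Every $S\in\cY$ has entries bounded by $1$ in absolute value, so $\E\,y^\top Sy\le1+16$. In particular,
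\[
\E\ip vy^2\le17,\qquad\E(1-w_Y(y))\le\E\,y^\top Yy\le17c.
\]

By the Cauchy--Schwarz inequality, $|(Yy)_i|\le\sqrt c\,(y^\top Yy)^{1/2}$. Since $2\sqrt z\,e^{-z}\le1$ for $z\ge0$, it follows that $|\partial_iw_Y|\le\sqrt c$. Therefore
\begin{align*}
\E|\partial_i(w_Y\ip vy^2)|&\le17\sqrt c+2\sqrt{17}\le26,\\
\E|\partial_i((1-w_Y)\ip vy)|&\le\sqrt{17c}+17c\le22\sqrt c.
\end{align*}
Inserting these three derivative bounds in~\eqref{eq:shift} proves the lemma.
\end{proof}

\section{Analysis of the filter}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
We use the decomposition
\begin{equation}\label{eq:decomp}
D-Q=(1-\eps)(G-Q)+\eps(B-Q).
\end{equation}
Let $F(Y)=(D-Q)w_Y$. As $0\le w_Y\le1$, we have $|F(Y)|\le\delta+\eps$ for $Y\in c\cY$. All of $Y_0,\dots,Y_T$ lie in $c\cY$, because $\cY$ is convex and contains $0$.

Put $h=c/T$, so that $w_{Y_{t+1}}=w_{Y_t}\exp(-h\,x^\top S_tx)$. Apply $e^{-z}\le1-z+z^2/2$ under $D$ and $e^{-z}\ge1-z$ under $Q$. This gives
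\[
F(Y_{t+1})\le F(Y_t)-hg_t+h^2b^2/2.
\]
Summing over $t$, and using $hT=c$ and $hb^2\le\zeta$, we obtain
\[
\min_tg_t\le2(\delta+\eps)/c+\zeta/2.
\]
Each $vv^\top$, $v\in V$, is feasible in the maximization that defines $g_t$. The returned weight therefore satisfies
\[
(D-Q)(w\ip vx^2)\le2(\delta+\eps)/c+2\zeta.
\]
By~\eqref{eq:decomp} and the hypotheses,
\[
\eps B(w\ip vx^2)\le\frac{2(\delta+\eps)}c+2\zeta+\delta+\eps\sigma^2\le\frac{3(\delta+\zeta+\eps\sigma^2)}c.
\]
Since $B$ is a probability measure and $0\le w\le1$, the Cauchy--Schwarz inequality yields
\[
\eps|B(w\ip vx)|\le\sqrt{3\eps(\delta+\zeta+\eps\sigma^2)/c}.
\]
Likewise $\eps|Q(w\ip vx)|\le\eps\sigma$. By~\eqref{eq:decomp}, the quantity in the lemma equals $\eps|(B-Q)(w\ip vx)|$. The claim follows from $\sqrt3+1\le3$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:red} and~\ref{thm:gauss}}\label{app:proofs}

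\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may take $\eps=1-|H|/m\le1/2$. Put $\kappa=\sqrt{(d+\log(1/\gamma))/m}$. By assumption, $\kappa$ is smaller than a universal constant of our choice.

Consider a round with guess $p=p_t$ and scale $s=s_t$. Write $\Delta=\|p-q\|_1$, and suppose that $\Delta\le s$. Let $G$ and $B$ be the empirical laws of $x=(N/n-p)/s$ over the honest and the dishonest batches, so that $D=(1-\eps)G+\eps B$. Let $\bar G$ be the average of $P_{q_j}$ over $j\in H$.

\emph{Sampling errors.} We claim that, with probability at least $1-\gamma$, in every round with $\Delta\le s$,
\begin{equation}\label{eq:sampling}
|(G-\bar G)f|+|(Q-P_p)f|\le C\kappa
\end{equation}
for all $f=w_Y\ip vx^l$ with $Y\in\cY$, $v\in V$ and $l\in\{0,1,2\}$.

For the honest batches, apply Lemma~\ref{lem:dev} below once, with centre $q$, scale $s_*$ and failure probability $\gamma/2$. In terms of $\xi=(N/n-q)/s_*$, we have $x=\lambda(\xi-a)$, where $\lambda=s_*/s\le1$ and $a=(p-q)/s_*$. Thus
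\[
f=w_{\lambda^2Y}(\xi-a)\,\big(\lambda\ip v\xi-\lambda\ip va\big)^l,\qquad\lambda|\ip va|\le\Delta/s\le1.
\]
Expanding the power expresses $f$ as a combination, with bounded coefficients, of functions covered by the lemma. The lemma is uniform in $a$ and $Y$, so it does not matter that $p$ depends on the data.

For the simulated batches, apply the lemma in each round conditionally on the past, with centre $p$, scale $s$ and failure probability $\gamma/(2J)$. Since $(d+\log(2J/\gamma))/(mJ)\lesssim\kappa^2$, the claim follows. We work on this event from now on.

\emph{One round.} Let $\Lambda=(\Delta+\eta)/s\le2$. Then $\|q_j-p\|_1\le\Lambda s$ for all $j\in H$, so Lemma~\ref{lem:compare} applies to each $P_{q_j}$ and hence to $\bar G$. Together with~\eqref{eq:sampling} and $P_p\ip vx^2\le1$, this verifies the hypotheses of Lemma~\ref{lem:filter} with $\delta=26\Lambda+C\kappa$ and $\sigma^2\le C$. We may take $b=4n$, because $\|x\|_1\le2/s\le2\sqrt n$ for every possible batch. This matches our choice of $T$.

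Let $\bar q$ be the average of $q_j$ over $j\in H$. Then $(\bar G-P_p)\ip vx=\ip v{\bar q-p}/s$. The third bound of Lemma~\ref{lem:compare} and~\eqref{eq:sampling} give
\[
\Big|(G-Q)(w\ip vx)-\frac{\ip v{\bar q-p}}s\Big|\le22\sqrt c\,\Lambda+C\kappa.
\]
Let $\tilde p=p+s(D-Q)(wx)$. Combine the last display with Lemma~\ref{lem:filter}, use $\zeta\le\kappa$, and maximize over $v\in V$. This gives
\[
\frac{\|\tilde p-\bar q\|_1}s\le\eps\Lambda+22\sqrt c\,\Lambda+C\kappa+C\sqrt{\eps(\Lambda+\kappa+\eps)/c}.
\]
Now $\eps\Lambda\le2\eps$, and $C\sqrt{\eps\Lambda/c}\le\sqrt c\,\Lambda+C^2c^{-3/2}\eps$. Since $c$ is a universal constant with $23\sqrt c\le1/8$, and $\|\bar q-q\|_1\le\eta$, we get
\[
\|\tilde p-q\|_1\le\frac{\Delta+\eta}8+\eta+Cs(\eps+\kappa).
\]
Projection onto $\mathbb S^d$ at most doubles the distance to $q$. Writing $\Delta_t=\|p_t-q\|_1$, we have shown that
\begin{equation}\label{eq:rec}
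\Delta_t\le s_t\quad\Longrightarrow\quad\Delta_{t+1}\le\Delta_t/4+C_1\big(\eta+s_t(\eps+\kappa)\big).
\end{equation}
Here $C_1\ge1$ is universal. It does not depend on $C_*$, since we used only $s_*\ge\max\{\eta,n^{-1/2}\}$.

\emph{Iteration.} Set $C_*=8C_1$. Choose the constants of the theorem so that $C_1(\eps+\kappa)\le1/8$. Initially $\Delta_0\le2\le s_0$. If $\Delta_t\le s_t$, then~\eqref{eq:rec} gives $\Delta_{t+1}\le s_t/2\le s_{t+1}$. Hence~\eqref{eq:rec} applies in every round. In the last $\lceil\log_2m\rceil$ rounds we have $s_t=s_*$, so
\[
\Delta_J\le\frac{s_*}m+\frac43C_1\big(\eta+s_*(\eps+\kappa)\big)\lesssim\eta+\frac{\eps+\kappa}{\sqrt n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Let $\ell=2k$ and $L=\lceil2n/\ell\rceil$, so that $\ell L\le3n$. By Kashin's theorem~\cite{kashin}, a uniformly random $\ell\times k$ matrix $U$ with orthonormal columns satisfies
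\begin{equation}\label{eq:kashin}
\|Uz\|_1\ge C^{-1}\sqrt k\,\|z\|_2\quad\text{for all }z\in\R^k,
\end{equation}
with probability at least $1-e^{-k/C}$. We draw such a matrix, or fix one that satisfies~\eqref{eq:kashin} in the statistical query setting. Label $2\ell\le d$ of the symbols by pairs $(i,\pm)$ with $i\le\ell$. The remaining symbols receive probability zero.

\emph{The kernel.} Let $X\sim N(\mu,I_k)$ and $\nu=U\mu$. All auxiliary variables $Z$ below are independent standard Gaussians. First form
\[
X'=UX+(I-UU^\top)Z\sim N(\nu,I_\ell).
\]
Then, for $i\le\ell$ and $a\le L$, form
\[
X_{ia}=\frac{X'_i}{\sqrt L}+Z_{ia}-\frac1L\sum_{a'=1}^LZ_{ia'}.
\]
Computing means and covariances shows that the $X_{ia}$ are independent, with laws $N(\nu_i/\sqrt L,1)$.

Finally, draw $n$ independent uniform indices from $\{1,\dots,\ell\}$. Each time $i$ is drawn, output $(i,\mathrm{sign}\,X_{ia})$ for the first unused $a$. If some index is drawn more than $L$ times, output an arbitrary batch. By the Chernoff bound, this happens with probability at most $\ell e^{-n/(3\ell)}\le\eps$. With an unlimited supply of variables $X_{ia}$, the output would have exactly the law $\mathsf M_{q_\mu}$, where
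\[
q_\mu(i,\pm)=\ell^{-1}\Phi(\pm\nu_i/\sqrt L).
\]
The kernel therefore satisfies the hypothesis of Lemma~\ref{lem:transfer} with $\varrho=\eps$. Running the given algorithm on the converted observations yields $\hat q$ with $\|\hat q-q_\mu\|_1\le a/\sqrt n$.

\emph{Decoding.} Note that $|\nu_i|\le\|\mu\|_2\le1$. Let $\hat\nu_i\in[-1,1]$ be the point for which $\Phi(\hat\nu_i/\sqrt L)$ is nearest to $\ell\hat q(i,+)$. Since $\Phi'$ is bounded below on $[-1,1]$,
\[
\|\hat\nu-\nu\|_1\le C\ell\sqrt L\,\|\hat q-q_\mu\|_1.
\]
Let $\hat\mu$ minimize $\|Uz-\hat\nu\|_1$ over $z\in\R^k$, which is a linear program. Then $\|U(\hat\mu-\mu)\|_1\le2\|\hat\nu-\nu\|_1$. By~\eqref{eq:kashin},
\[
\|\hat\mu-\mu\|_2\le C\sqrt{\ell L}\,\|\hat q-q_\mu\|_1\le Ca.
\]
The statement on statistical queries follows from Lemma~\ref{lem:transfer}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sq}]
Apply Theorem~\ref{thm:red} with $k=\lfloor d/4\rfloor$ and with $\eps/2$ in place of $\eps$. Its condition on $n$ holds, and $dn\le k^3$ for large $d$. An algorithm as in the corollary would thus estimate the Gaussian mean to error $Cc_A\eps\sqrt{\log(1/\eps)}$, using at most $k^{3A}$ queries of tolerance at least $k^{-3A}$. For small $c_A$, this contradicts the result of~\cite{dks} with $M=\lceil3A\rceil$.
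\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
\emph{Initialization.} With probability at least $0.95$, the polynomial-time algorithm of~\cite{dkk16} returns a Gaussian within total variation distance $C\eps\log^{3/2}(1/\eps)$ of the truth. Apply to the data the affine map that sends this Gaussian to $N(0,I)$. Denote the transformed points by $z$, and put
\[
x=(z,\,zz^\top-I).
\]
We view $x$ in the space of pairs consisting of a vector and a symmetric matrix, with the norm $|\cdot|$ that combines the Euclidean and Frobenius norms. For $\theta=(u,M)$, let $P_\theta$ be the law of $x$ when $z\sim N(u,I+M-uu^\top)$. Then $P_\theta x=\theta$.

Let $\Theta$ be a ball around $0$ of sufficiently small universal radius. For small $\eps_0$, the true parameter $\theta^*$ lies in $\Theta$, because total variation distance to $N(0,I)$ controls these parameters~\cite{dmr}. For $\theta,\theta'\in\Theta$ and unit vectors $v$, the explicit formula for the Gaussian $\chi^2$-divergence and Gaussian hypercontractivity give
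\[
\chi^2(P_{\theta'}\|P_\theta)\le C|\theta'-\theta|^2,\qquad P_\theta\ip vx^4\le C.
\]

\emph{Comparison.} Let $V$ be the unit sphere and $\cY=\{S\succeq0:\mathrm{tr}\,S\le1\}$. For $Y\in c\cY$, we have $P_\theta(1-w_Y)^4\le P_\theta(x^\top Yx)\le Cc$. Write $\Lambda=|\theta^*-\theta|$. The Cauchy--Schwarz inequality gives $|(P_{\theta^*}-P_\theta)f|\le C\Lambda(P_\theta f^2)^{1/2}$, and hence
\begin{equation}\label{eq:gcomp}
\begin{gathered}
|(P_{\theta^*}-P_\theta)w_Y|+|(P_{\theta^*}-P_\theta)(w_Y\ip vx^2)|\le C\Lambda,\\
|(P_{\theta^*}-P_\theta)((1-w_Y)\ip vx)|\le Cc^{1/4}\Lambda.
\end{gathered}
\end{equation}

\emph{Sampling errors.} We run $J=\lceil\log_2(1/\eps)\rceil$ rounds and simulate $m$ points in each. In the honest sample and in each simulated sample, the points have the form $z=Ay+u$. Here the $y$ are independent standard Gaussian vectors, and $\|A\|\le2$ and $\|u\|_2\le1$. The pair $(A,u)$ may depend on the data.

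Let $\rho=C\sqrt{d+\log m}$. With probability at least $0.99$, all these $y$ have norm at most $\rho$. We delete all data points with $\|z\|_2>2\rho+1$. This removes only adversarial points, and it allows us to take $b=\rho^C$ in Lemma~\ref{lem:filter}.

For $\|y\|_2\le\rho$, the functions $w_Y(x)\ip vx^l$, $l\le2$, are bounded by $\rho^C$ and are $\rho^C$-Lipschitz in $(A,u,Y,v)$. These parameters range over a set of dimension $O(d^4)$ and diameter at most $\rho^C$. Apply Hoeffding's inequality to the functions restricted to $\|y\|_2\le\rho$, with a union bound over a $1/m$-net of the parameters and over the samples. By the fourth moment bound, the restriction changes each expectation by at most $1/m$. It follows that, with probability at least $0.99$, all empirical means of these functions are within $\rho^C\sqrt{d^4\log(m\rho)/m}$ of their expectations. This is at most $\eps$ when $m\ge(d/\eps)^C$.

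\emph{Iteration.} Start at $\theta=0$. In each round, let $D$ be the empirical law of $x$ over the data, and let $Q$ be its empirical law over a sample from $P_\theta$. Run the filter with $\zeta=\eps$ and $T=\lceil b^2/\eps\rceil$. Replace $\theta$ by the Euclidean projection of $\theta+(D-Q)(wx)$ onto $\Theta$.

By~\eqref{eq:gcomp}, Lemma~\ref{lem:filter} applies with $\delta=C(\Lambda+\eps)$ and $\sigma^2\le C$. As in the proof of Theorem~\ref{thm:main}, the new error is at most
\[
(\eps+Cc^{1/4})\Lambda+C\eps+C\sqrt{\eps(\Lambda+\eps)/c}.
\]
Choose $c$ and $\eps_0$ so that $\eps+Cc^{1/4}\le1/4$. The new error is then at most $\Lambda/2+C\eps$. After $J$ rounds, $\Lambda\le C\eps$, and the $\chi^2$-bound gives total variation distance at most $C\eps$. Undoing the affine map completes the proof.
\end{proof}

\section{An auxiliary lemma}

The following uniform bound is what gives the optimal number of batches in Theorem~\ref{thm:main}. The sets $V$ and $\cY$ are those of Lemma~\ref{lem:compare}.

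\begin{lemma}\label{lem:dev}
Let $r\in\mathbb S^d$ and $s\ge n^{-1/2}$. Let $N_1,\dots,N_m$ be the counts of independent batches with laws $\mathsf M_{r_j}$, where $\|r_j-r\|_1\le s$. Put $\xi_j=(N_j/n-r)/s$ and $\kappa=\sqrt{(d+\log(1/\gamma))/m}$. With probability at least $1-\gamma$,
\[
\Big|\frac1m\sum_{j=1}^m\big(f(\xi_j)-\E f(\xi_j)\big)\Big|\le C(\kappa+\kappa^2)
\]
simultaneously for all $f(\xi)=w_Y(\xi-a)\ip v\xi^l$ with $Y\in\cY$, $a\in\R^d$, $v\in V$ and $l\in\{0,1,2\}$.
\end{lemma}

\begin{proof}
Fix $v$ and $l$, and let $W$ be the supremum of the left-hand side over $Y$ and $a$. Write $\alpha_j=\ip v{\xi_j}^l$.

The mean of $\xi_j$ has $\ell_1$-norm at most $1$. Its centred part is a sum of $n$ independent centred vectors, each of $\ell_1$-norm at most $2/\sqrt n$. Hence $\E\|\xi_j\|_2^4\le C$. By Hoeffding's inequality, $\ip v{\xi_j}$ has bounded sub-Gaussian norm, and so $\alpha_j$ has bounded sub-exponential norm.

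\emph{The expectation of $W$.} Define
\[
\pi_i=\frac1m\sum_j\E[\alpha_j^2\xi_{ji}^2],\qquad\|g\|_\pi^2=\sum_i\pi_ig_i^2.
\]
By the Cauchy--Schwarz inequality, $\sum_i\pi_i\le C$. Let $\omega_j$ be independent uniform signs. The $i$th coordinate of $m^{-1}\sum_j\omega_j\alpha_j\xi_j$ has second moment $\pi_i/m$. Therefore, for $R\ge1$,
\[
\E\sup_{\|g\|_\pi\le R}\Big|\frac1m\sum_j\omega_j\alpha_j\ip g{\xi_j}\Big|\le R\sqrt{d/m}.
\]
Set
\[
Z(R)=\sup_{\|g\|_\pi\le R}\Big(\Big|\frac1m\sum_j\omega_j\alpha_j\cos\ip g{\xi_j}\Big|+\Big|\frac1m\sum_j\omega_j\alpha_j\sin\ip g{\xi_j}\Big|\Big).
\]
The maps $t\mapsto\alpha_j\sin(t/\alpha_j)$ and $t\mapsto\alpha_j(\cos(t/\alpha_j)-1)$ are $1$-Lipschitz and vanish at $0$. We take them to be zero if $\alpha_j=0$. Apply the contraction principle~\cite[Theorem 4.12]{lt} conditionally on the batches, and use $\E|m^{-1}\sum_j\omega_j\alpha_j|\le C/\sqrt m$. This gives $\E Z(R)\le CR\sqrt{d/m}$.

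For $g\sim N(0,2Y)$, we have $w_Y(\xi-a)=\E_g\cos\ip g{\xi-a}$. Moreover, $\E_g\|g\|_\pi^2\le2\sum_i\pi_i\le C$. By the addition formula for the cosine and Markov's inequality, for all $Y$ and $a$,
\[
\Big|\frac1m\sum_j\omega_jf(\xi_j)\Big|\le\E_gZ\big(\max\{1,\|g\|_\pi\}\big)\le C\sum_{k\ge0}4^{-k}Z(2^k).
\]
The right-hand side does not depend on $Y$ or $a$, and its expectation is at most $C\sqrt{d/m}$. Symmetrization now gives $\E W\le C\sqrt{d/m}$.

\emph{Concentration.} We have $|f(\xi_j)|\le|\alpha_j|$ for all $Y$ and $a$. When the batches are revealed one at a time, the $j$th increment of the Doob martingale of $mW$ is therefore bounded in absolute value by $|\alpha_j|+\E|\alpha_j|$. This bound is independent of the earlier batches and has bounded sub-exponential norm. Each increment thus has conditional moment generating function at most $e^{C\lambda^2}$ for $|\lambda|\le1/C$. The Chernoff bound gives
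\[
W\le\E W+C\big(\sqrt{t/m}+t/m\big)
\]
with probability at least $1-e^{-t}$. Take $t=d\log2+\log(3/\gamma)$, and apply a union bound over the $3\cdot2^d$ choices of $(l,v)$.
\end{proof}

\end{document}
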